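\documentclass[12pt]{amsart}

\usepackage{mathtools,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks]{hyperref}
\setlist[enumerate]{label=\textnormal{(\alph*)}}

\newtheoremstyle{thmstyle}{}{}{\itshape}{}{\bfseries}{. }{0pt}{\thmnumber{#2.\ }\thmname{#1}}
\newtheoremstyle{defnstyle}{}{}{}{}{\bfseries}{.}{ }{\thmnumber{#2.\ }\thmname{#1}}
\newtheoremstyle{thingstyle}{}{}{}{}{\bfseries}{. }{0pt}{}
\theoremstyle{thmstyle}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{defnstyle}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ontheproofs}[thm]{On the proofs}
\newtheorem*{results}{Summary of main results}
\newtheorem*{notation}{Notation}
\theoremstyle{thingstyle}
\newtheorem{thing}[thm]{}
\numberwithin{equation}{thm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
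\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_\mathrm{m}}
\newcommand{\Fbar}{\overline{\F}_p}
\newcommand{\hb}{\mathfrak{h}^\circ}
\newcommand{\tb}{\mathfrak{t}^\circ}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\ceq}{\coloneqq}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}

\title[Torsion birational motives over $\overline{\mathbb F}_p$]{Torsion birational motives and stable birational types over the algebraic closure of a finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

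\begin{abstract}
For every odd prime $p$, we exhibit a smooth projective family of unirational fivefolds over $\overline{\mathbb F}_p$ with infinitely many stable birational types, and in fact infinitely many torsion birational motives. In a second family of unirational varieties, parametrized by elliptic curves, the stable birational type of every member determines the curve up to an isogeny of odd degree. The reason is that a Milnor operation ties a Brauer class to torsion-free cohomology, so that Frobenius eigenvalues become stable birational invariants.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

\noindent
The birational motive of a smooth projective variety $X$ is obtained from its Chow motive by discarding all correspondences supported over a divisor (\cite{ks}).
It depends only on the stable birational type of $X$, and over an algebraically closed field it decomposes as
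\[
\hb(X)=\mathbf1\oplus\tb(X).
\]
When $X$ is unirational, or an Enriques surface, the summand $\tb(X)$ is killed by a positive integer.
For an Enriques surface $S$, it comes from the torsion Chow motive $\ft(S)$ of Gorchinskiy--Orlov (\cite{go}; see also \cite{sy}).

Huryn and Newman recently showed that $\ft(S)$ varies with $S$ (\cite[Theorem 1.8]{hn}).
Their proof degenerates $S$ along a valuation of the base field, so it says nothing over $\Fbar$, which has no nontrivial valuations.
They leave that case open, and explain that a theorem of Schoen (\cite{schoen}) leads one to expect their invariants to carry no information there (\cite[Remark 1.12]{hn}).
The difficulty is not special to Enriques surfaces.
The integral cohomology groups are constant in a smooth family, and the rational cohomology, which does vary, appears to be invisible to a torsion object.
This suggests three questions over $\Fbar$.
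\begin{enumerate}
\item
Can a torsion birational motive, or the stable birational type of a unirational variety, take infinitely many values in a smooth projective family?
\item
Can it remember the parameters of the family?
\item
Can the algebraicity of a torsion class of degree $4$ on the product of a variety and a curve, which is the invariant used in \cite{hn}, depend on the curve?
\end{enumerate}

\begin{results}
For every odd $p$, the answer to all three questions is yes; precise statements are in \S\ref{sec:results}.
We study unirational fivefolds $X_L$, analogous to the Artin--Mumford threefold, each of which comes with a curve $C_L$ of genus $36$.
Over any algebraically closed field of characteristic not $2$, and for every $L$, we prove that a part of $H^1(C_L)$ occurs in the cohomology of \emph{every} smooth projective variety stably birational to $X_L$.
Over $\Fbar$, we use this mechanism to
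\begin{enumerate}
\item
show that each stable birational type occurs among the $X_L$ with density zero, and that there are infinitely many pairwise non-isomorphic $\tb(X_L)$.
\item
construct a family of unirational varieties $R_E$, indexed by elliptic curves, in which $\hb(R_E)$ is a summand of $\hb(R_{E'})$ at the prime $2$ if and only if $E$ and $E'$ are related by an isogeny of odd degree.
\item
give a torsion class on $X_L\times C_{L'}$ which is algebraic when $L=L'$ and is not algebraic when the two Jacobians have no common factor.
\end{enumerate}
All of this is unconditional.
We do not settle the question for Enriques surfaces themselves; see Remark \ref{rmk:limits}.
\end{results}

\noindent
Let us place these results among earlier ones.
Over uncountable fields, Shinder (\cite{shinder}) and Schreieder (\cite{schreieder}) used degenerations to show that the stable birational type varies in families of Fano hypersurfaces.
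The closest result to ours is recent work of Voisin (\cite{voisin}).
She shows that if $X$ is a very general cubic or quartic threefold, or a very general quartic or sextic double solid, then every rationally connected variety stably birational to $X$ has third Betti number at least $b_3(X)$, and she compares stable birational types by means of isogeny classes of intermediate Jacobians.
These theorems concern very general varieties.
Ours applies to each member of the family, and this is what gives access to $\Fbar$.
We know of no earlier bounded family of rationally connected varieties over $\Fbar$ which has been shown to contain infinitely many stable birational types.

The varieties $X_L$ are not new.
They are resolutions of linear sections of the double quintic symmetroid studied by Hosono--Takagi (\cite{ht}), and they belong to the series of generalizations of the Artin--Mumford threefold (\cite{am}) considered by Ottem--Rennemo (\cite{or}), whose comparison with a classifying space we use.
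The relation between $X_L$ and $C_L$ is the one suggested by the homological projective duality of \cite{ht} and \cite{rennemo}.
Steenrod operations have served as obstructions to algebraicity since Atiyah--Hirzebruch (\cite{ah}), and Benoist--Ottem (\cite{bo}) used them to detect stable birational invariants; our Proposition \ref{prop:birational} is a form of their argument.
Playing the topology of a Brauer class against a Hodge structure goes back to Kresch (\cite{kresch}).
The new point is that an operation applied to a Brauer class can produce an indivisible class in \emph{torsion-free} cohomology, and that the resulting birational invariant then has moduli.

\begin{notation}
The following conventions are in force throughout.
\begin{itemize}
\item
The field $k$ is algebraically closed of characteristic not $2$, and $p$ is an odd prime. Varieties are irreducible.
\item
Cohomology is \'etale cohomology, except in the proof of Proposition \ref{prop:topology}. A bar denotes reduction modulo $2$. We omit Tate twists when no Galois action is involved.
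\item
Galois actions refer to a finitely generated subfield of $k$ over which all the varieties and cycles under discussion are defined. For Abelian varieties over such a field, $H^1(-,\Q_2)$ is semisimple and its equivariant maps are spanned by homomorphisms (\cite{tate}, \cite{zarhin}, \cite{fw}). We call this \emph{Tate's theorem}.
\end{itemize}
\end{notation}

\section{Statements of main results}
\label{sec:results}

\begin{thing}
\label{thing:bir}
We use covariant birational motives with $\Z$-coefficients. For smooth projective $X$ and $Y$,
\[
\Hom(\hb(X),\hb(Y))=\CH_0(Y_{k(X)})
\]
is the quotient of $\CH_{\dim X}(X\times Y)$ by the cycles which do not dominate $X$, and composition is induced by composition of correspondences (\cite[\S2.3]{ks}).
Write
\[
X\preceq Y
\]
if there are morphisms $f\colon\hb(X)\to\hb(Y)$ and $g\colon\hb(Y)\to\hb(X)$ such that $g\circ f$ is an odd multiple of the identity.
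This holds if $X$ and $Y$ are stably birational, if $\tb(X)$ is a summand of $\tb(Y)$, or if there is a generically finite dominant map $Y\dashrightarrow X$ of odd degree.
\end{thing}

\begin{thing}
\label{thing:setup}
Let $\Sigma$ be the space of symmetric $5\times5$ matrices $\phi$, viewed as bilinear forms on $V\ceq k^5$.
Its dual $\Sigma^\vee$ is the space of symmetric matrices $T$, paired with $\Sigma$ by $\tr(\phi T)$.
Call a $7$-dimensional subspace $L\subseteq\Sigma$ \emph{regular} if $\phi T\neq0$ for all nonzero $\phi\in L$ and $T\in L^\perp$.
The regular subspaces form an open subscheme $B$ of $\Gr(7,15)$ over $\Z[1/2]$, dense in every fiber.

Fix a regular $L$, and let $Z\subseteq\PP(L)=\PP^6$ be the quintic hypersurface $\det\phi=0$.
A quadric of rank $4$ in $\PP^4$ contains two families of planes, so the rank-$4$ locus of $Z$ has an \'etale double cover.
Normalize $Z$ in this cover, and blow up the finitely many points lying over forms of rank $2$.
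The result is a smooth projective unirational fivefold, which we denote by $X_L$.
The matrices of rank $2$ in $\PP(L^\perp)=\PP^7$ form a smooth projective curve $C_L$ of genus $36$; let $J_L$ be its Jacobian.
These assertions are checked in \S\ref{sec:fivefold}.
\end{thing}

\begin{thm}
\label{thm:main}
Let $L$ be any regular subspace over $k$, and let $Y$ be a smooth projective variety with $X_L\preceq Y$.
Then the Galois modules $H^5(Y,\Q_2)$ and $H^1(C_L,\Q_2)(-2)$ have a common irreducible subquotient.
If $X_L\preceq X_{L'}$, then $\Hom(J_L,J_{L'})\neq0$.
\end{thm}

\begin{thm}
\label{thm:density}
Let $k=\Fbar$.
\begin{enumerate}
\item
Let $Y$ be a smooth projective variety over $k$, defined over $\F_q$.
The closed points $L$ of $B_{\F_q}$ with $X_L\preceq Y$ form a set of Dirichlet density zero.
\item
There are regular subspaces $L_1,L_2,\dots$ over $k$ such that $X_{L_i}\not\preceq X_{L_j}$ whenever $i\neq j$.
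In particular, the unirational fivefolds $X_{L_i}$ are pairwise not stably birational, and the $2$-torsion birational motives $\tb(X_{L_i})$ are pairwise non-isomorphic.
\end{enumerate}
\end{thm}

\noindent
In the next family, we can determine the relation $\preceq$ completely.

\begin{thing}
\label{thing:RE}
Fix a regular $L$ and put $X\ceq X_L$.
For an elliptic curve $E$, the involution $\iota(e,x,y)\ceq(-e,y,x)$ of $E\times X\times X$ has smooth fixed locus $E[2]\times\Delta_X$.
Let $R_E$ be the quotient by $\iota$ of the blowup along this locus.
It is a smooth projective variety of dimension $11$, and it varies in a smooth projective family with $E$.
The generic fiber of $R_E\to E/{\pm1}=\PP^1$ is the Weil restriction of $X_{k(E)}$ to $k(\PP^1)$, so $R_E$ is unirational.
\end{thing}

\begin{thm}
\label{thm:torelli}
Let $k=\Fbar$.
There is a regular subspace $L$ over $k$ such that, for all elliptic curves $E$ and $E'$ over $k$, we have $R_E\preceq R_{E'}$ if and only if there is an isogeny $E'\to E$ of odd degree.
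In particular, the stable birational type of $R_E$ determines $E$ up to such an isogeny.
\end{thm}

\noindent
For the last statement, let $\beta\in H^2(X_L,\Z/2)$ be the class of Proposition \ref{prop:topology}, and let $\gamma\in H^3(X_L,\Z_2)$ be its Bockstein, a class of order $2$.
Let $\eta\in H^1(C_L,\Z_2)$ lift the class of the connected double cover $\tilde C_L\to C_L$ of \eqref{thing:curve}.

\begin{thm}
\label{thm:tate}
Let $L$ be any regular subspace over $k$.
\begin{enumerate}
\item
The class $\gamma\otimes\eta\in H^4(X_L\times C_L,\Z_2)$ is algebraic.
\item
If $D$ is a smooth projective curve with $\Hom(J_L,\operatorname{Jac}D)=0$, then no nonzero class in $\gamma\otimes H^1(D,\Z_2)\subseteq H^4(X_L\times D,\Z_2)$ is algebraic.
\end{enumerate}
\end{thm}

\begin{ontheproofs}
The Milnor operation $Q$ of degree $3$ commutes with algebraic correspondences and kills divisor classes.
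Hence the action of a correspondence on $Q\beta$, for a class $\beta$ of degree $2$, depends only on the underlying morphism of birational motives (\S\ref{sec:milnor}).

In \S\ref{sec:fivefold}, we show that $X_L$ carries a class $\beta$ for which $Q\beta$ is the reduction of an indivisible element $u$ of the lattice $H^5(X_L,\Z_2)$.
Here the dimension matters.
The Lefschetz theorem reaches just far enough to give $Q\beta\neq0$, while Poincar\'e duality kills the obstruction to lifting $Q\beta$ to an integral class.
A correspondence which is birationally the identity must fix $u$ modulo $2$, and so cannot act by zero on $H^5(X_L,\Q_2)$.

Appendix \ref{appx:count} compares the latter group with $H^1(C_L,\Q_2)$, and \S\ref{sec:monodromy} shows that its monodromy is large.
The four theorems are then proved in \S\ref{sec:proofs}.
\end{ontheproofs}

\begin{rmk}
\label{rmk:limits}
The argument needs non-torsion cohomology in degree $5$, so it cannot apply to Enriques surfaces.
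Whether two of them can have non-isomorphic torsion motives over $\Fbar$ remains open.
In fact our examples are of a different kind: $\tb(X_L)$ is torsion, but it does not come from any torsion Chow motive (Remark \ref{rmk:nolift}).
\end{rmk}

\section{A Milnor operation on birational motives}
\label{sec:milnor}

\noindent
In this section, all varieties are smooth and projective over $k$ unless otherwise stated, and cohomology has coefficients in $\Z/2$.

\begin{thing}
\label{thing:wu}
The operation $Q\ceq\Sq^1\Sq^2+\Sq^2\Sq^1$ has degree $3$, commutes with pullback, and is a derivation.
It vanishes on $H^0$, and for $\zeta\in H^1$ we have
\begin{equation}
\label{eq:deg1}
Q\zeta=\zeta^4=(\Sq^1\zeta)^2.
\end{equation}
Thus $Q\zeta$ is the reduction of a torsion class with $\Z_2$-coefficients, and it is zero if $\zeta$ lifts to $\Z_2$-coefficients.

We need two known results.
The first is the relative Wu theorem (\cite[Proposition 3.1]{ss}; see also \cite{benoist}).
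For a morphism $\nu$ with virtual normal bundle $N_\nu$, it says that $\Sq(\nu_*x)=\nu_*(\Sq(x)\cdot c(N_\nu))$, where $\Sq$ is the total Steenrod square and $c$ the total Chern class.
In particular,
\begin{equation}
\label{eq:wu}
\Sq^1\nu_*x=\nu_*\Sq^1x
\quad\text{and}\quad
\Sq^2\nu_*x=\nu_*(\Sq^2x+c_1(N_\nu)\,x).
\end{equation}
The second is Gabber's theorem that every projective variety, possibly singular, has a smooth projective alteration of odd degree (\cite[Theorem 2.1]{it}).
\end{thing}

\begin{lem}
\label{lem:Q}
The operation $Q$ commutes with pushforward and vanishes on algebraic classes, so it commutes with the action of algebraic correspondences.
The operation $\Sq^2$ takes algebraic classes to algebraic classes.
\end{lem}

\begin{proof}
Put $c_1\ceq c_1(N_\nu)$. Since $\Sq^1c_1=0$, the formulas \eqref{eq:wu} give
\[
Q\nu_*x=\nu_*\big(\Sq^1\Sq^2x+c_1\Sq^1x+\Sq^2\Sq^1x+c_1\Sq^1x\big)=\nu_*Qx.
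\]
By Gabber's theorem, an algebraic class is a sum of classes $\nu_*1$, and we have $Q\nu_*1=0$ and $\Sq^2\nu_*1=\nu_*c_1$.
Finally, a correspondence acts by a pullback, a product with an algebraic class, and a pushforward.
\end{proof}

\noindent
A cycle $\Theta\in\CH_{\dim X}(X\times Y)$ gives degree-preserving maps $\Theta^*\colon H^i(Y)\to H^i(X)$, with any coefficients.

\begin{prop}
\label{prop:birational}
Let $\Theta,\Theta'\in\CH_{\dim M}(M\times M)$ induce the same endomorphism of $\hb(M)$, and let $\xi\in H^i(M)$.
\begin{enumerate}
\item
If $i=2$, then $\Theta^*Q\xi=\Theta'^*Q\xi$.
\item
If $i=3$, then $\Theta^*Q\xi-\Theta'^*Q\xi$ is the reduction of a torsion class in $H^6(M,\Z_2)$.
\end{enumerate}
\end{prop}

\begin{proof}
We may replace $\Theta-\Theta'$ by a subvariety $N\subseteq M\times M$ whose first projection $W$ has codimension $c\geq1$.
Let $\nu\colon\tilde W\to W\subseteq M$ be a smooth projective alteration of odd degree.
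The algebra $k(\tilde W)\otimes_{k(W)}k(N)$ has odd dimension over $k(N)$, so one of its residue fields has odd degree.
This gives a subvariety $\tilde N\subseteq\tilde W\times M$ mapping onto $N$ with odd degree.
Hence $N^*\xi=\nu_*\zeta$, where $\zeta\ceq\tilde N^*\xi\in H^{i-2c}(\tilde W)$, and
\[
N^*Q\xi=QN^*\xi=\nu_*Q\zeta
\]
by Lemma \ref{lem:Q}.
This vanishes if $\deg\zeta\leq0$.
The only other case is $i=3$ and $c=1$, where \eqref{eq:deg1} applies.
\end{proof}

\section{The Brauer class of an Artin--Mumford fivefold}
\label{sec:fivefold}

\noindent
We first justify the assertions of \eqref{thing:setup}, and then prove the main topological statement, Proposition \ref{prop:topology}.

\begin{thing}
\label{thing:curve}
The conormal space at $\phi$ to the locus of matrices of the same rank as $\phi$ is $\{T:\phi T=0\}$.
So $L$ is regular if and only if $\PP(L)$ is transverse to all the rank strata of $\PP(\Sigma)$, and also if and only if $\PP(L^\perp)$ is transverse to all those of $\PP(\Sigma^\vee)$.
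By Bertini's theorem, applied to each stratum, a general $L$ is regular.
The strata of ranks $1,2,3,4$ have dimensions $4,8,11,13$.
Thus neither $\PP(L)$ nor $\PP(L^\perp)$ contains a matrix of rank $1$; the loci of ranks $2,3,4$ in $\PP(L)$ are smooth of dimensions $0,3,5$; and $C_L$ is a smooth projective curve.

The map $(x,y)\mapsto xy^{\mathrm t}+yx^{\mathrm t}$ presents $C_L$ as the quotient of
\[
\tilde C_L\ceq\{(x,y)\in\PP(V)\times\PP(V):\phi(x,y)=0\text{ for all }\phi\in L\}
\]
by the fixed-point--free involution exchanging $x$ and $y$.
This is a complete intersection of seven divisors of bidegree $(1,1)$.
It is therefore connected, with canonical bundle $\mathcal O(2,2)$ of degree $2\binom84=140$.
Hence $C_L$ has genus $36$.
\end{thing}

\begin{thing}
\label{thing:smooth}
Near a point of rank $r$ of $\PP(L)$, the tautological form is the orthogonal sum of a nondegenerate form of rank $r$ and a symmetric matrix $s$ of size $5-r$ vanishing at the point.
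By transversality, the entries of $s$ on and above the diagonal are part of a system of \'etale coordinates, and $Z$ is given by $\det s=0$.
\'Etale locally, the normalized double cover of \eqref{thing:setup} is then the pullback of
\[
(a,b)\mapsto s=\begin{pmatrix}a^2&ab\\ab&b^2\end{pmatrix}
\quad\text{if }r=3,
\qquad\text{and}\qquad
m\mapsto s=m+m^{\mathrm t}
\quad\text{if }r=2,
\]
where $m$ ranges over the $3\times3$ matrices of rank at most $1$.
So the cover is smooth except over the forms of rank $2$, where it is the cone over $\PP^2\times\PP^2$.
Therefore $X_L$ is smooth, and its exceptional divisor $\Xi$ is a disjoint union of copies of $\PP^2\times\PP^2$.
The local models are valid over $\Z[1/2]$, so the $X_L$ are the geometric fibers of a smooth projective family over the connected scheme $B$.
\end{thing}

\begin{lem}
\label{lem:BG}
Let $G\ceq(\GL_2\times\GL_2)/\Gm$ over $\C$, with $\Gm$ embedded diagonally.
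Then $H^5(BG,\Z)=0$, and there is a class $w\in H^2(BG,\Z/2)$ with $Qw\neq0$.
\end{lem}

\begin{proof}
The first projection $G\to\PGL_2$ is split by the diagonal, so $H^*(B\!\PGL_2,\Z/2)=\F_2[w_2,w_3]$ injects into $H^*(BG,\Z/2)$.
By Wu's formulas, $Qw_2=\Sq^2w_3=w_2w_3\neq0$.
Take $w\ceq w_2$.

The same projection defines a $\PP^1$-bundle $\pi\colon BG'\to BG$, where $G'$ is the preimage of a Borel subgroup.
The group $G'$ retracts onto $\Gm\times\GL_2$, so $H^5(BG',\Z)=0$, and the Gysin sequence of this $2$-sphere bundle reads
\[
H^4(BG',\Z)\xrightarrow{\pi_*}H^2(BG,\Z)\to H^5(BG,\Z)\to0.
\]
Let $V_1$ and $V_2$ be the standard representations of the two copies of $\GL_2$.
The group $H^2(BG,\Z)$ is the character group of $G$.
It injects into the cohomology of $B(\GL_2\times\GL_2)$, with image generated by $c_1(V_2)-c_1(V_1)$.
If $l\subseteq V_1$ is the line fixed by the Borel subgroup, then $\Hom(l,V_2)$ is a representation of $G'$.
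Pulling back to $B(\GL_2\times\GL_2)$ and writing $h\ceq c_1(l^\vee)$, we find
\[
\pi_*c_2(\Hom(l,V_2))=\pi_*\big(h^2+h\,c_1(V_2)+c_2(V_2)\big)=c_1(V_2)-c_1(V_1).
\]
So $\pi_*$ is surjective.
\end{proof}

\begin{prop}
\label{prop:topology}
Let $L$ be regular, and put $X\ceq X_L$.
Then $X$ is connected, $H^5(X,\Z_2)$ is torsion-free, and there are classes $\beta\in H^2(X,\Z/2)$ and $u\in H^5(X,\Z_2)$ such that
\[
Q\beta=\bar u\neq0.
\]
\end{prop}

\begin{proof}
The isomorphisms given by smooth and proper base change commute with Steenrod operations.
By \eqref{thing:smooth}, we may therefore assume that $k=\C$ and that $L$ is general, and we may use singular cohomology.

Put $X^\circ\ceq X\smallsetminus\Xi$.
We first recall from \cite[\S2.2 and \S3.3]{or} the construction of a $5$-connected map $X^\circ\to BG$, that is, a map bijective on $\pi_i$ for $i\leq4$ and surjective on $\pi_5$.
The group $G$ acts on the space $M_2$ of $2\times2$ matrices by $m\mapsto g_1mg_2^{-1}$; it is the identity component of the similitude group of the quadratic form $\det$.
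Let $U\subseteq\Hom(V,M_2)$ be the set of maps along which $\det$ pulls back to a form of rank at least $3$.
Then $G$ acts freely on $U$, and $U/G$ is the normalized double cover of the locus of forms of rank $3$ or $4$ in $\PP(\Sigma)$.
It is smooth of dimension $13$.
The complement of $U$ consists of the maps whose image has dimension at most $2$ or is a degenerate hyperplane, and it has codimension $3$.
So $U$ is $4$-connected, and $U/G\to BG$ is $5$-connected.
Moreover, $X^\circ$ is the preimage of a general linear subspace of codimension $8$ under the quasi-finite map $U/G\to\PP(\Sigma)$.
By the Lefschetz theorem of Goresky--MacPherson (\cite[Part II, \S1.2]{gm}), the inclusion $X^\circ\to U/G$ is $(13-8)$-connected.

In particular, $X$ is connected, and $H_i(BG,X^\circ;\Z)=0$ for $i\leq5$.
By universal coefficients, $H^5(BG,\Z/2)\to H^5(X^\circ,\Z/2)$ is injective and $H^6(BG,X^\circ;\Z)$ is torsion-free.
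Since $H^5(BG,\Z)=0$ by Lemma \ref{lem:BG}, the group $H^5(X^\circ,\Z)$ embeds into $H^6(BG,X^\circ;\Z)$, so it is torsion-free too.

The divisor $\Xi$ has no odd cohomology, so its Gysin sequence shows that $H^2(X,\Z/2)\to H^2(X^\circ,\Z/2)$ is surjective and that $H^5(X,\Z)\to H^5(X^\circ,\Z)$ is injective.
Thus $H^5(X,\Z)$ is torsion-free.
Let $\beta\in H^2(X,\Z/2)$ extend the pullback to $X^\circ$ of the class $w$ of Lemma \ref{lem:BG}.
Then $Q\beta$ is nonzero, because it is nonzero on $X^\circ$.

Finally, $X$ is a closed oriented $10$-manifold, so the torsion of $H^6(X,\Z)$ is dual to that of $H^5(X,\Z)$ and vanishes.
Hence $H^5(X,\Z)\to H^5(X,\Z/2)$ is surjective, and we take for $u$ any preimage of $Q\beta$.
\end{proof}

\begin{lem}
\label{lem:unirational}
There is a smooth conic bundle $P$ over a dense open subset of $X_L$ whose total space is rational.
In particular, $X_L$ is separably unirational and $2\cdot\tb(X_L)=0$.
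\end{lem}

\begin{proof}
Consider the scheme of pairs $(\phi,I)\in\PP(L)\times\Gr(3,V)$ with $\phi|_I=0$.
Its fiber over a form of rank $5$, $4$, $3$, or $2$ is, respectively, empty, two lines, a curve, or of dimension $3$.
The part $P$ lying over the forms of rank $4$ is a smooth conic bundle over an open subset of $X_L$, so it is irreducible of dimension $6$.
The rest has dimension at most $4$.
On the other hand, the fiber over any $I$ is a nonempty linear space, being cut out by six linear equations in $\PP^6$.
As $\dim\Gr(3,V)=6$, the map $P\to\Gr(3,V)$ is birational.
A point of degree $2$ on the generic conic shows that twice the identity of $\hb(X_L)$ factors through $\hb(\Gr(3,V))=\mathbf1$.
\end{proof}

\noindent
We will also need the rational cohomology of $X_L$. The following is proved in Appendix \ref{appx:count}.

\begin{prop}
\label{prop:cohomology}
For every regular $L$, the Galois modules $H^5(X_L,\Q_2)$ and $H^1(C_L,\Q_2)(-2)$ have isomorphic semisimplifications, and $H^i(X_L,\Q_2)=0$ for all other odd $i$.
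If $L$ is defined over $\F_q$, every Frobenius eigenvalue on $H^{2i}(X_L,\Q_2)$ is $q^i$ times a root of unity.
\end{prop}

\section{Frobenius eigenvalues of the curves \texorpdfstring{$C_L$}{CL}}
\label{sec:monodromy}

\noindent
In this section, $k=\Fbar$.
Let $H$ be the $72$-dimensional symplectic $\Q_2$-vector space underlying the local system $L\mapsto H^1(C_L,\Q_2)$ on $B_{\F_p}$, and let $\mathcal G_0\subseteq\Sp(H)$ be the image of $\pi_1(B_k)$.

\begin{lem}
\label{lem:monodromy}
The subgroup $\mathcal G_0$ is open in $\Sp(H)$.
\end{lem}

\begin{proof}
Let $L_0\subseteq\Sigma$ be a general subspace of dimension $6$, and let $S\subseteq\PP(L_0^\perp)$ be the locus of rank $2$.
As in \eqref{thing:curve}, $S$ is a smooth projective surface with an \'etale double cover which is a complete intersection of ample divisors in $\PP^4\times\PP^4$.
So $S$ is connected and $H^1(S,\Q_2)=0$.
Its general hyperplane sections are curves $C_L$ with $L\supseteq L_0$ regular.

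We claim that some hyperplane section of $S$ has a nondegenerate double point.
Fix a matrix $T=xy^{\mathrm t}+yx^{\mathrm t}$ of rank $2$ and a form $\phi$ whose kernel is spanned by $x$ and $y$.
On the rank-$2$ stratum of $\PP(\Sigma^\vee)$, the linear form $\phi$ vanishes to order $2$ at $T$, and its Hessian is the quadratic form $(\dot x,\dot y)\mapsto\phi(\dot x,\dot y)$, of rank $6$, on the tangent space $V/kx\oplus V/ky$.
If $L_0$ is general among the subspaces of $T^\perp$, then the tangent plane to $S$ at $T$ is a general plane in this space, and the Hessian is nondegenerate on it.
The pairs $(T,L_0)$ with $L_0\subseteq T^\perp$ form an irreducible variety dominating $\Gr(6,\Sigma)$, so the claim follows.

By the claim and \cite[\S3]{katz}, a general pencil of hyperplane sections of $S$ is a Lefschetz pencil.
Since $H^1(S,\Q_2)=0$, its vanishing cycles span $H$ (\cite[\S4.3]{weil2}).
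By the theorem of Kazhdan--Margulis (\cite[Th\'eor\`eme 5.10]{weil1}), the monodromy group of the pencil is open in $\Sp(H)$.
\end{proof}

\begin{prop}
\label{prop:density}
Let $H'$ be a finite-dimensional $\Q_2$-representation of the absolute Galois group of $\F_q$.
The closed points $L$ of $B_{\F_q}$ at which some positive power of Frobenius has a common eigenvalue on $H$ and on $H'$ form a set of density zero.
\end{prop}

\begin{proof}
At such a point, the quotient of a Frobenius eigenvalue on $H$ by one on $H'$ is a root of unity of degree at most $72\dim H'$ over $\Q_2$.
Its order therefore divides an integer $N$ independent of $L$.
Let $\mathcal G$ be the image of $\pi_1(B_{\F_q})$ in $\GSp(H)\times\GL(H')$, and let $\mathcal Z\subseteq\mathcal G$ be the set of $(g,g')$ such that $g^N$ and $g'^N$ have a common eigenvalue.
It is closed and stable under conjugation.

On a coset of $\mathcal G_0\times1$ in $\mathcal G$, the element $g'$ is constant, while by Lemma \ref{lem:monodromy} the element $g$ ranges over an open subset of a coset of $\Sp(H)$.
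Diagonal matrices show that no number is an eigenvalue of $g^N$ for all $g$ in a coset of $\Sp(H)$.
So $\mathcal Z$ meets each coset of $\mathcal G_0\times1$ in a proper Zariski closed subset, and it has Haar measure zero.
We conclude by the Chebotarev density theorem (\cite[Theorem 7]{serre}).
\end{proof}

\begin{defn}
\label{defn:admissible}
Let $L$ be a regular subspace defined over a finite field, and let $\lambda_1,\dots,\lambda_{72}$ be the Frobenius eigenvalues of $C_L$.
Call $L$ \emph{admissible} if no positive power of any $\lambda_i$, or of any $\lambda_i/\lambda_j$ with $i\neq j$, lies in a compositum of quadratic number fields.
This condition does not depend on the field of definition.
\end{defn}

\begin{prop}
\label{prop:admissible}
Admissible subspaces exist.
\end{prop}

\begin{proof}
Let $K/\Q_2$ be the unramified extension of degree $72$, let $\sigma$ generate its Galois group, and put $K^-\ceq\{z\in K:\sigma^{36}z=-z\}$.
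For nonzero $\delta\in K^-$, the pairing $\tr_{K/\Q_2}(\delta x\,\sigma^{36}y)$ is symplectic.
Use it to identify $H$ with $K$.
By Lemma \ref{lem:monodromy}, multiplication by $\exp z$ belongs to $\mathcal G_0$ for all sufficiently small $z\in K^-$.
A primitive $72$nd root of unity is an eigenvalue of $\sigma$ on $K^-$, so we may choose such a $z$ with
\begin{equation}
\label{eq:log}
(\sigma^2-1)(\sigma^i-\sigma^j)z\neq0
\quad\text{whenever }i\not\equiv j\pmod{72}.
\end{equation}
By the Chebotarev density theorem, there are closed points $L$ of $B_{\F_p}$ having a Frobenius element arbitrarily close to $\exp z$.
By Krasner's lemma, its eigenvalues are then the conjugates $\sigma^i\lambda$ of an element $\lambda\in K$ close to $\exp z$, and we can arrange that $\log\lambda$ satisfies \eqref{eq:log}.
Then $\sigma^2$ fixes no positive power of $\sigma^i\lambda$ or of $\sigma^i\lambda/\sigma^j\lambda$.
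But an element of $K$ lying in a compositum of quadratic number fields generates an extension of $\Q_2$ which is cyclic and of exponent at most $2$, so it is fixed by $\sigma^2$.
\end{proof}

\section{The birational motives of \texorpdfstring{$X_L$ and $R_E$}{XL and RE}}
\label{sec:proofs}

\noindent
Throughout this section, $X\ceq X_L$, and $\beta$ and $u$ are as in Proposition \ref{prop:topology}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Represent the morphisms $f$ and $g$ of \eqref{thing:bir} by cycles, denoted by the same letters.
Then $g\circ f$ induces the same endomorphism of $\hb(X)$ as an odd multiple of the diagonal.
By Proposition \ref{prop:birational}(a),
\[
f^*g^*\bar u=f^*g^*Q\beta=Q\beta=\bar u\neq0.
\]
So $f^*g^*u$ is a nonzero element of the torsion-free group $H^5(X,\Z_2)$, and the composite of Galois-equivariant maps
\[
H^5(X,\Q_2)\xrightarrow{g^*}H^5(Y,\Q_2)\xrightarrow{f^*}H^5(X,\Q_2)
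\]
is nonzero.
The first assertion now follows from Proposition \ref{prop:cohomology}.
If $Y=X_{L'}$, the same proposition shows that $H^1(C_L,\Q_2)$ and $H^1(C_{L'},\Q_2)$ have a common irreducible subquotient, and Tate's theorem gives the second assertion.
\end{proof}

\begin{rmk}
\label{rmk:nolift}
Suppose $\tb(X)$ were the birational motive of a torsion summand of the Chow motive of a smooth projective variety.
Then the identity of $\hb(X)$ would be induced by a correspondence factoring through the sum of that summand and $\mathbf1$.
Such a correspondence acts by zero on $H^5(X,\Q_2)$, contrary to the proof above.
So the decomposition of \cite{go} has no analogue for unirational fivefolds.
\end{rmk}

\begin{proof}[Proof of Theorem \ref{thm:density}]
For (a), combine Theorem \ref{thm:main} with Proposition \ref{prop:density} for $H'\ceq H^5(Y,\Q_2)(2)$.

For (b), suppose that $L_1,\dots,L_n$ have been chosen and are defined over $\F_q$.
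Proposition \ref{prop:density} for $H'\ceq\bigoplus_iH^1(C_{L_i},\Q_2)$ provides $L_{n+1}$ such that $J_{L_{n+1}}$ has no isogeny factor in common with any $J_{L_i}$, $i\leq n$.
Now apply Theorem \ref{thm:main}.
The motives are $2$-torsion by Lemma \ref{lem:unirational}.
\end{proof}

\begin{thing}
\label{thing:st}
We now prepare for the proof of Theorem \ref{thm:torelli}.
Let $k=\Fbar$, let $L$ be admissible, and fix $o\in X(k)$.
Put $M\ceq E\times X$, and let $\tilde R$ be the blowup of $E\times X\times X$ in \eqref{thing:RE}.
We have the quotient map $\rho\colon\tilde R\to R_E$ and the projection $\varpi\colon\tilde R\to M$ to the first two factors.
The subvariety $M\times\{o\}$ meets the center of the blowup transversally in four points.
Let $j\colon\tilde M\to\tilde R$ be its strict transform and $b\colon\tilde M\to M$ the blowdown.
Define correspondences $s$ from $M$ to $R_E$ and $t$ from $R_E$ to $M$ by
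\[
s\ceq(b,\rho j)_*[\tilde M]
\quad\text{and}\quad
t\ceq(\rho,\varpi)_*[\tilde R].
\]
On general points, $s$ sends $(e,x)$ to the orbit of $(e,x,o)$, and $t$ sends the orbit of $(e,x,y)$ to the zero-cycle $(e,x)+(-e,y)$.
Thus, if $\epsilon\colon M\to M$ is the map $(e,x)\mapsto(-e,o)$, then
\begin{equation}
\label{eq:ts}
t\circ s=\id+\epsilon\quad\text{on }\hb(M).
\end{equation}
On rational cohomology, we likewise have $s^*t^*=b_*j^*(1+\iota^*)\varpi^*=\id+\epsilon^*$.

Put $\Lambda\ceq H^5(X,\Z_2)$ and $\Lambda_E\ceq H^1(E,\Z_2)\otimes\Lambda$.
The latter is a torsion-free K\"unneth summand of $H^6(M,\Z_2)$, and $\epsilon^*$ kills it.
So $t^*$ embeds it as a direct summand:
\begin{equation}
\label{eq:split}
H^6(R_E,\Z_2)/\text{torsion}=\Lambda_E\oplus K_E.
\end{equation}
By Proposition \ref{prop:cohomology} and the K\"unneth and blowup formulas, the only contribution of odd cohomology to $H^6(\tilde R,\Q_2)$ consists of two copies of $\Lambda_E\otimes\Q_2$, which $\iota$ exchanges.
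Therefore, over a sufficiently large $\F_q$, the only Frobenius eigenvalue on $K_E$ is $q^3$.
\end{thing}

\begin{proof}[Proof of Theorem \ref{thm:torelli}]
Take $L$ admissible, as we may by Proposition \ref{prop:admissible}.
An isogeny $E'\to E$ of odd degree induces a dominant map $R_{E'}\dashrightarrow R_E$ of the same degree, so $R_E\preceq R_{E'}$.

Conversely, let $f$ and $g$ be cycles witnessing $R_E\preceq R_{E'}$, and put $\Theta\ceq t\circ g\circ f\circ s$.
By \eqref{eq:ts}, $\Theta$ induces an odd multiple of $\id+\epsilon$ on $\hb(M)$.
For $a\in H^1(E,\Z_2)$, we have $Q(\bar a\otimes\beta)=\bar a\otimes\bar u$ by \eqref{eq:deg1}, and $\epsilon^*$ kills this class.
So Proposition \ref{prop:birational}(b) shows that $\Theta^*$ fixes $\bar a\otimes\bar u$ up to the reduction of a torsion class.
A torsion class has no component in $\Lambda_E$.
Hence the component $\theta\colon\Lambda_E\to\Lambda_E$ of $\Theta^*$ satisfies
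\begin{equation}
\label{eq:theta}
\theta(a\otimes u)\equiv a\otimes u\pmod2
\quad\text{for all }a\in H^1(E,\Z_2).
\end{equation}

Work over a large finite field $\F_q$, with Frobenius $F$.
The eigenvalues of $F$ on $\Lambda_E$ are the numbers $q^2\pi\lambda_i$, where $\pi$ is an eigenvalue on $H^1(E)$ and the $\lambda_i$ are as in Definition \ref{defn:admissible}.
Since $\pi$ has degree at most $2$ over $\Q$, admissibility shows that none of them is $q^3$.
By construction $\theta$ factors through $H^6(R_{E'},\Z_2)/\text{torsion}$, so by \eqref{eq:split} for $E'$, it is a composite of $F$-equivariant maps
\[
\Lambda_E\xrightarrow{\theta_1}\Lambda_{E'}\xrightarrow{\theta_2}\Lambda_E.
\]
The action of $F$ is semisimple on $H^1(E)$ and $H^1(E')$, and also on $\Lambda$, where its eigenvalues are distinct.
If $\pi'$ is an eigenvalue on $H^1(E')$ and $\pi\lambda_i=\pi'\lambda_j$, then $i=j$ by admissibility, and so $\pi=\pi'$.
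It follows that $\theta_1$ and $\theta_2$ commute not only with $F\otimes F$ but also with $F\otimes1$.

Write $A\ceq H^1(E,\Z_2)$ and $A'\ceq H^1(E',\Z_2)$, viewed as $\Z_2[F]$-modules.
Since $\bar u\neq0$, there is a linear form $\kappa\colon\Lambda\to\Z_2$ with $\kappa(u)=1$.
The composite
\[
A\xrightarrow{-\otimes u}\Lambda_E\xrightarrow{\theta_1}\Lambda_{E'}\xrightarrow{\theta_2}\Lambda_E\xrightarrow{1\otimes\kappa}A
\]
is the identity modulo $2$ by \eqref{eq:theta}, hence an automorphism.
All the maps are $\Z_2[F]$-linear when $F$ acts on the first tensor factor only.
So $A$ is a direct summand of $A'^{\oplus72}$.
In particular, $F$ has the same eigenvalues $\pi$ and $q/\pi$ on $A$ as on $A'$.

We now apply the Krull--Schmidt theorem for $\Z_2[F]$-modules which are finite over $\Z_2$.
If $A'$ is indecomposable, then $A\cong A'$, since the ranks agree.
Otherwise, both are direct sums of two modules of rank $1$ with the same eigenvalues, and again $A\cong A'$.
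Finally, $\Hom(E',E)\otimes\Z_2=\Hom_{\Z_2[F]}(A,A')$ over $\F_q$ by \cite{tate}.
A homomorphism $E'\to E$ congruent modulo $2$ to an isomorphism $A\to A'$ is an isogeny of odd degree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tate}]
(a).
Over $k(X)$, the tautological form $\phi$ has rank $4$ and its nondegenerate part has trivial discriminant.
That part is therefore similar to the norm form $n_{\mathcal A}$ of a quaternion algebra $\mathcal A$, and the generic fiber of the conic bundle $P$ of Lemma \ref{lem:unirational} is the conic of $\mathcal A$.
The image of $\beta$ in $\Br(k(P))$ is unramified over $k$, so it vanishes, $P$ being rational.
Hence the image of $\beta$ in $\Br(k(X))$ is a multiple of $[\mathcal A]$.

The generic point of $C_L$ can be written as $T=vv^{\mathrm t}-d\,v'v'^{\mathrm t}$, where $v$ and $v'$ are linearly independent and $k(\tilde C_L)=k(C_L)(\sqrt d)$.
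Over $k(X\times C_L)$, the relation $\tr(\phi T)=0$ says that $\phi(v,v)=d\,\phi(v',v')$.
The kernel of $\phi$ is a line, so it does not contain both $v$ and $v'$.
Thus the Pfister form $n_{\mathcal A}\otimes\langle1,-d\rangle$ is isotropic, and the symbol $[\mathcal A]\cup(d)$ is zero.

So $\beta\otimes\bar\eta$ comes from cohomology with supports in a divisor $W\subseteq X\times C_L$, and its Bockstein $\gamma\otimes\eta$ comes from a torsion class with supports in $W$.
On the smooth locus of $W$, purity identifies this with a torsion class in $H^2(-,\Z_2(1))$, and such a class vanishes on a dense open subset by the Kummer sequence.
Therefore $\gamma\otimes\eta$ is supported in codimension $2$, which means that it is algebraic.

(b).
Suppose that $\gamma\otimes a$ is nonzero and algebraic; then $\bar a\neq0$.
We have $\bar\gamma=\Sq^1\beta$ and $\Sq^1\Sq^2\beta=\Sq^1(\beta^2)=0$, so $\Sq^2\bar\gamma=Q\beta=\bar u$.
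By the Cartan formula and Lemma \ref{lem:Q}, the class
\[
\Sq^2(\bar\gamma\otimes\bar a)=\bar u\otimes\bar a
\]
is the reduction of the class of a cycle of codimension $3$ on $X\times D$.
The K\"unneth component of that class in the torsion-free group $H^5(X,\Z_2)\otimes H^1(D,\Z_2)(3)$ is nonzero and Galois-invariant.
It defines a nonzero equivariant map $H^1(D,\Q_2)(-2)\to H^5(X,\Q_2)$.
By Proposition \ref{prop:cohomology} and Tate's theorem, $\Hom(J_L,\operatorname{Jac}D)\neq0$.
\end{proof}

\appendix

\section{Counting points on \texorpdfstring{$X_L$}{XL}}
\label{appx:count}

\noindent
We prove Proposition \ref{prop:cohomology}.
Let $L$ be a regular subspace defined over $\F_q$, and write $|-|$ for the number of $\F_q$-points.
For a form $\phi$ of even rank, put $\chi(\phi)\ceq1$ if its two families of maximal isotropic subspaces are defined over $\F_q$, and $\chi(\phi)\ceq-1$ otherwise.
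Let $n_2$ be the number of forms of rank $2$ in $\PP(L)(\F_q)$, and let $e_r$ be the sum of $\chi$ over those of rank $r\in\{2,4\}$.

\begin{thing}
We count the pairs $(\phi,x)\in\PP(L)\times\PP(V)$ with $\phi(x,x)=0$ in two ways.
Each $x$ imposes one condition on $\phi$, because $L^\perp$ contains no matrix of rank $1$.
A quadric of rank $r$ in $\PP^4$ has $|\PP^3|$ points if $r$ is odd, and $|\PP^3|+\chi(\phi)q^{4-r/2}$ points if $r$ is even.
Hence
\begin{equation}
\label{eq:count1}
q^2e_4+q^3e_2=|\PP^4||\PP^5|-|\PP^3||\PP^6|=q^4+q^5.
\end{equation}
\end{thing}

\begin{thing}
Next we count the pairs $(\phi,\{x,y\})\in\PP(L)\times\Sym^2\PP(V)$ with $\phi(x,y)\neq0$.
Projecting to the second factor gives $q^6(|\Sym^2\PP^4|-|C_L|)$.
For fixed $\phi$ of rank $r$, the number of pairs is $(a_r+b_r)/2$, where $a_r$ counts the $(x,y)\in\PP^4(\F_q)^2$ with $\phi(x,y)\neq0$, and $b_r$ counts the points of $\PP^4(\F_{q^2})$ at which the Hermitian form defined by $\phi$ is nonzero.
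A Hermitian form of rank $r$ on $\F_{q^2}^5$ vanishes on $q^9+(-1)^r(q-1)q^{9-r}$ vectors.
So
\[
a_r=\sum_{i=0}^{r-1}q^{8-i}
\quad\text{and}\quad
b_r=\sum_{i=0}^{r-1}(-1)^iq^{8-i}.
\]
Their average is $q^8+q^6+q^4$ for $r=5$, is $q^8+q^6$ for $r\in\{3,4\}$, and is $q^8$ for $r=2$.
Therefore
\[
q^6\big(|\Sym^2\PP^4|-|C_L|\big)=(q^8+q^6+q^4)|\PP^6|-q^4|Z|-q^6n_2.
\]
Substituting $|\Sym^2\PP^4|=1+q+2q^2+2q^3+3q^4+2q^5+2q^6+q^7+q^8$, we obtain
\begin{equation}
\label{eq:count2}
|Z|=|\PP^5|+q^2|C_L|-q^2n_2.
\end{equation}
\end{thing}

\begin{proof}[Proof of Proposition \ref{prop:cohomology}]
The fiber of $X_L\to Z$ over $\phi\in Z(\F_q)$ has $1+\chi(\phi)$ rational points if $\phi$ has rank $4$, and one if it has rank $3$.
If $\phi$ has rank $2$, the fiber is a form $\Xi_\phi$ of $\PP^2\times\PP^2$.
By \eqref{eq:count1} and \eqref{eq:count2},
\[
|X_L|=|\PP^5|+q^2+q^3+q^2|C_L|
+\sum_{\operatorname{rank}\phi=2}\big(|\Xi_\phi|-1-\chi(\phi)q-q^2\big).
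\]
This holds over every finite extension of $\F_q$.
Every term on the right other than $q^2|C_L|$ is the trace of Frobenius on a virtual representation whose eigenvalues are roots of unity times integral powers of $q$.
Separating weights by the Weil conjectures (\cite{weil1}), we find that Frobenius has the same characteristic polynomial on $H^5(X_L,\Q_2)$ as on $H^1(C_L,\Q_2)(-2)$, that the other odd cohomology groups vanish, and that the even ones are as stated.

The groups $H^i(X_L,\Q_2)$ and $H^1(C_L,\Q_2)$ are the stalks of lisse sheaves on $B$, which is regular, connected, and of finite type over $\Z[1/2]$.
By the Chebotarev density theorem, the sheaves given by $H^5(X_L,\Q_2)$ and $H^1(C_L,\Q_2)(-2)$ have the same character.
This proves the proposition over any $k$.
\end{proof}

\end{document}
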